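\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conventions}[itheorem]{Conventions}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{notations}[thm]{Notations}
\newtheorem{constr}[thm]{Construction}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{thm}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
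\newcommand{\id}{{\rm id}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\Teich}{{\rm Teich}}

\title[Automorphisms isotopic to the identity]
{Automorphisms isotopic to the identity on surfaces of general type
and on canonically polarized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a simply connected surface $S$ with ample canonical sheaf and an involution $\sigma$ of $S$ which acts trivially on $H^*(S,\Z)$. So $\sigma$ is isotopic to the identity through homeomorphisms. On the product of $S$ with any projective manifold of positive dimension it becomes isotopic to the identity through diffeomorphisms. Hence in each dimension $n\geq 3$ there are canonically polarized manifolds which are not rigidified in the sense of Catanese, and whose Kuranishi space does not embed in the Teichm\"uller space.

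The surface is obtained by gluing two of Xiao's fibrations of genus two along a reducible fibre, and by smoothing the corresponding pair of rational curves in the compactified moduli stack of curves of genus two.
\end{abstract}
\maketitle
\tableofcontents

On a complex projective curve of genus at least two, the identity is the only automorphism acting trivially on the first cohomology. For this reason the Teichm\"uller space carries a universal family, and level structures lead to fine moduli schemes.

Following Catanese \cite{Cat}, a compact complex manifold $X$ is called {\em rigidified} if no automorphism other than the identity lies in the identity component ${\rm Diff}^0(X)$ of the diffeomorphism group. This is the condition needed to compare the Kuranishi space $\Def(X)$ with the Teichm\"uller space $\Teich(X)$, the space of complex structures modulo ${\rm Diff}^0(X)$. Canonically polarized manifolds have finite automorphism groups, and one may ask whether all of them are rigidified. For surfaces of general type the question is raised in \cite{Cat}. Its variants, where one only requires the automorphism to be homotopic to the identity or to act trivially on cohomology, are discussed in \cite{CL}.

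We will show that the homotopical and the topological variant have a negative answer for surfaces, and that the question itself has a negative answer in all higher dimensions.

\begin{itheorem}\label{in.1}
There exist a non-singular complex projective surface $S$ and an automorphism $\sigma$ of $S$ of order two with:
\begin{enumerate}
\item[i.] The sheaf $\omega_S$ is ample, $K_S^2=2$ and $p_g(S)=0$.
\item[ii.] $S$ is simply connected.
\item[iii.] $\sigma$ acts as the identity on $H^*(S,\Z)$.
\end{enumerate}
\end{itheorem}

It is the combination of ii) and iii) which makes the isotopy theorems for four-manifolds available.

\begin{itheorem}\label{in.2}
For $S$ and $\sigma$ as in Theorem~\ref{in.1} one has:
\begin{enumerate}
\item[iv.] $\sigma$ is isotopic to the identity through homeomorphisms of $S$. In particular it is homotopic to the identity.
\item[v.] For each projective manifold $T$ of positive dimension, the involution $\sigma\times\id_T$ lies in ${\rm Diff}^0(S\times T)$.
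\end{enumerate}
\end{itheorem}

For the surfaces we construct, $\sigma$ does not extend to all small deformations. So one obtains:

\begin{icorollary}\label{in.3}
For each $n\geq 3$ there exists an $n$-dimensional projective manifold $X$ with $\omega_X$ ample, simply connected if $n\geq 4$, such that:
\begin{enumerate}
\item[a.] $X$ is not rigidified.
\item[b.] The map $\Def(X)\to\Teich(X)$ is not injective on any neighborhood of the origin.
\end{enumerate}
\end{icorollary}

We do not know whether $\sigma$ lies in ${\rm Diff}^0(S)$, so the differentiable version of the question remains open in dimension two. Either $S$ is not rigidified, or $\sigma$ is a holomorphic automorphism which is topologically, but not smoothly, isotopic to the identity.\vspace{.1cm}

Automorphisms of surfaces acting trivially on cohomology have been studied since the work of Peters \cite{Pet}. On surfaces of general type with irregularity $q\geq 3$ there are none except the identity \cite{CLZ}. Examples which act trivially on rational cohomology can be found in \cite{Cai} and \cite{CLZ}, and \cite{CF} contains one which acts trivially on integral cohomology. Those surfaces have infinite fundamental groups. We are not aware of an earlier example of a surface of general type, or of a canonically polarized manifold, with a non-trivial automorphism homotopic to the identity. The first simply connected surfaces of general type with $p_g=0$ and $K^2=2$ are due to Lee and Park \cite{LP}, and involutions on surfaces with those invariants are studied in \cite{CMP}.

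Our surface is fibred over $\BP^1$ in curves of genus two, and $\sigma$ is the hyperelliptic involution of the fibres. There are six reducible fibres, and their components together with $K_S$ span $H^2(S,\Q)$. So iii) will be easy, once one has a simply connected fibration of this type.

The construction has two ingredients. The first is a fibration of genus two with seven singular fibres, found by Xiao \cite{Xia}. We present it in Section~\ref{xi}, using the gluing of elliptic curves along torsion points as in Frey and Kani \cite{FK}. The second is the smoothing of trees of rational curves (see \cite[II.7]{Kol}), applied in Section~\ref{gl} to the union of two such fibrations. Baykur and Korkmaz \cite{BK} used twisted fibre sums of Lefschetz fibrations with the same singular fibres to obtain small simply connected symplectic four-manifolds, and our construction is a holomorphic counterpart of theirs. In the holomorphic setting one needs a single curve occurring as a fibre in both families. It is chosen in Set-up~\ref{gl.1}. The three properties listed in Lemma~\ref{gl.2} will give the simple connectedness of $S$, the ampleness of $\omega_S$ and the vanishing of the obstructions, respectively.

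The proof of Theorem~\ref{in.1} is finished in Section~\ref{pr}. Theorem~\ref{in.2} and Corollary~\ref{in.3} are shown in Sections~\ref{is} and~\ref{ku}.

\begin{conventions}
All varieties are defined over $\C$, and homology groups have integral coefficients. Numerical equivalence is denoted by $\equiv$.\\[.1cm]
$\bullet$ $\sM$ denotes the moduli stack of stable curves of genus two, a smooth proper Deligne--Mumford stack of dimension three. Its boundary is $\Delta=\Delta_0+\Delta_1$, where $\Delta_0$ and $\Delta_1$ correspond to non-separating and to separating nodes.\\[.1cm]
$\bullet$ A stable curve $C$ is of {\em compact type} if all its nodes are separating. Then its Jacobian $J(C)$ is a principally polarized abelian variety.\\[.1cm]
$\bullet$ Principally polarized abelian varieties are identified with their duals, and $\hat\psi$ is the dual of a homomorphism $\psi$.\\[.1cm]
$\bullet$ Discs and other representatives of analytic germs will be shrunk whenever necessary.
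\end{conventions}

\section{Stable families of curves of genus two}\label{st}

\begin{setup}\label{st.1}
Let $f:X\to B=\BP^1$ be a family of stable curves of genus two with smooth general fibre $F$, and let $\xi:B\to\sM$ be the induced morphism. Write $\sE=f_*\omega_{X/B}$ and $\lambda=\deg(\sE)$. A node of a fibre has multiplicity $k$ if $X$ is locally given by $uv=t^k$, for a local parameter $t$ on $B$. Let $\delta_0$ and $\delta_1$ be the numbers of non-separating and of separating nodes, counted with multiplicities. Mumford's relation \cite{Mum} and the formula for the canonical class of $\sM$ (see \cite[Section 2]{HM}) say that
\begin{equation}\label{eqst.1}
10\lambda=\delta_0+2\delta_1\mbox{ \ \ and \ \ }
\deg(\xi^*T_\sM)=2\delta_0+2\delta_1-13\lambda.
\end{equation}
By the uniqueness of stable models, the hyperelliptic involution of the generic fibre extends to an involution $\sigma$ of $X$ over $B$. It acts as $-1$ on $\sE$. Hence, if a fibre is the union of two elliptic curves, $\sigma$ maps each of them to itself.

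The surface $X$ is non-singular if and only if all nodes have multiplicity one. In this case the holomorphic and the topological Euler characteristic are
\begin{equation}\label{eqst.2}
\chi(\sO_X)=\lambda-1\mbox{ \ \ and \ \ } e(X)=\delta_0+\delta_1-4.
\end{equation}
Moreover the closure $R$ of the set of Weierstrass points of the smooth fibres is a union of fixed curves of $\sigma$, hence non-singular. Its class is given by \cite[Theorem 2.2]{EH} as $R\equiv 3K_{X/B}-(\lambda+\delta_1)F$. Since $K_{X/B}\equiv K_X+2F$, this reads
\begin{equation}\label{eqst.3}
3K_X\equiv R+(\lambda+\delta_1-6)F.
\end{equation}
\end{setup}

\begin{lemma}\label{st.2}
There is an injection $S^2(\sE^\vee)\to\xi^*T_\sM$, which is an isomorphism over the points whose fibre $C$ is of compact type. The resulting identification
$$
T_{\sM,[C]}=S^2(\Lie\, J(C))
$$
only depends on $C$. For $C$ smooth it is the differential of the period map.
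\end{lemma}
\begin{proof}
For the universal curve $\pi$ over $\sM$ one has $\pi_*\omega_\pi^2=\Omega^1_\sM(\log\Delta)$. Here the residue along the branch of $\Delta$ belonging to a node $uv=0$ is the coefficient of $(du/u)^2$. A global section of the dualizing sheaf has no residue in a separating node. So the multiplication of sections defines a morphism
$$
{\rm m}:S^2(\pi_*\omega_\pi)\longrightarrow\Omega^1_\sM(\log\Delta_0).
$$
For smooth curves of genus two, ${\rm m}$ is bijective and it is the codifferential of the period map. By \eqref{eqst.1} the source and the target of $\xi^*{\rm m}$ have the degrees $3\lambda$ and $13\lambda-\delta_0-2\delta_1=3\lambda$. Hence $\xi^*{\rm m}$ is an isomorphism. We compose the inverse of its dual with $\xi^*T_\sM(-\log\Delta_0)\to\xi^*T_\sM$.
\end{proof}

\begin{lemma}\label{st.3}
Assume in~\ref{st.1} that $X$ is non-singular.
\begin{enumerate}
\item[a.] If $\lambda+\delta_1=4$ and if $R$ contains three sections of $f$, then $X$ is birationally ruled.
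\item[b.] If $\lambda+\delta_1=8$, if $K_X^2>0$, and if $R$ contains no section of $f$, then $\omega_X$ is ample.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be a component of $R$, of degree $d$ over $B$. Since $R$ is non-singular, one has $R\cdot\Gamma=\Gamma^2$. So \eqref{eqst.3} and the adjunction formula give
\begin{equation}\label{eqst.4}
4K_X\cdot\Gamma=2g(\Gamma)-2+(\lambda+\delta_1-6)\cdot d.
\end{equation}
In a) the three sections $\Gamma_1$, $\Gamma_2$, $\Gamma_3$ are disjoint, and $K_X\cdot\Gamma_i=\Gamma_i^2=-1$. The effective divisor $D=F+\Gamma_1+\Gamma_2+\Gamma_3$ has non-negative degree on each of its components, hence it is nef. Since $K_X\cdot D=2-3<0$, all plurigenera of $X$ vanish, and $X$ is birationally ruled.

In b) we use the Nakai--Moishezon criterion. Let $\Gamma$ be an irreducible curve in $X$. If $\Gamma$ lies in a fibre, then $K_X\cdot\Gamma>0$, since the fibres are stable. If $\Gamma$ lies in $R$, then $d\geq 2$, and \eqref{eqst.4} gives $4K_X\cdot\Gamma\geq 2d-2>0$. For all other curves \eqref{eqst.3} implies $3K_X\cdot\Gamma\geq 2F\cdot\Gamma>0$.
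\end{proof}

In order to decide whether $R$ contains sections, we will use the classical description of the two-torsion points of $J(F)$.

\begin{notations}\label{st.4}
Let $W$ be the set of the six Weierstrass points of $F$. The group $J(F)[2]$ is the group of even subsets of $W$ modulo complements, and the Weil pairing is the parity of the intersection. Each non-zero element is represented by a unique subset with two elements. In particular the symmetric group of $W$ acts faithfully on $J(F)[2]$.

For a subset $U\subset W$ with three elements, let $P(U)$ be the plane whose non-zero elements are the three pairs contained in $U$. The map $U\mapsto P(U)$ is a bijection onto the set of planes on which the Weil pairing is non-degenerate, and $P(U)^\perp=P(W\setminus U)$. A permutation of $W$ preserving $P(U)$ preserves $U$, and it permutes the points of $U$ in the same way as the non-zero elements of $P(U)$.
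\end{notations}

Finally let us recall the description of the fundamental group of a Lefschetz fibration (see \cite[Sections 8.1 and 8.2]{GS} or \cite{ABKP}).

\begin{lemma}\label{st.5}
Assume that $X$ is non-singular and that each singular fibre has exactly one node. Then $\pi_1(F)\to\pi_1(X)$ is surjective, and all vanishing cycles lie in its kernel. If $f$ has a section, the kernel is normally generated by the vanishing cycles of a system of simple paths from $f(F)$ to the critical values, disjoint except for their starting point.
\end{lemma}

\section{The fibrations of Xiao}\label{xi}

The fibrations in this section are those of \cite{Xia}. We include their construction, since we have to know their reducible fibres, their monodromy and their first order deformations.

\begin{constr}\label{xi.1}
Let $E$ be an elliptic curve without complex multiplication. Consider pairs $(E',\alpha)$, where $E'$ is an elliptic curve and where $\alpha:E[3]\to E'[3]$ is an isomorphism which inverts the Weil pairing. They have a fine moduli scheme $Y$, the modular curve of level three. The curve $Y$ is the complement of four cusps in $B=\BP^1$, and the universal elliptic curve is the Hesse pencil. It has multiplicative reduction in the cusps, its Hodge bundle $\sL$ on $B$ has degree one, and its monodromy group is the principal congruence subgroup $\Gamma(3)$.

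For $b=(E'_b,\alpha_b)\in Y$ put
$$
A_b=(E\times E'_b)/{\rm Graph}(\alpha_b).
$$
The graph is maximal isotropic in $(E\times E'_b)[3]$. Hence three times the product polarization descends to a principal polarization of the abelian scheme $A\to Y$. Both $E$ and $E'_b$ embed in $A_b$. We write $\iota:E\to A_b$ for the first embedding, so that $E'_b=\Ker(\hat\iota)$.

For the geometric generic point $b$ of $Y$ the curves $E$ and $E'_b$ are not isogenous. So they are the only elliptic subgroups of $A_b$, and the polarization has degree three on both. Hence $A_b$ is not a polarized product, and it is the Jacobian of a smooth curve of genus two. This curve being hyperelliptic, it has a model over $\C(B)$ whose polarized Jacobian is the generic fibre of $A$ (see \cite{Ser}). The latter has semistable reduction everywhere on $B$. By \cite[Theorem 2.4]{DM} the curve extends to a stable family
$$
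f_E:X_E\longrightarrow B,\mbox{ \ \ inducing \ \ }\xi_E:B\longrightarrow\sM.
$$
The relative Jacobian of $f_E$ is the connected N\'eron model. So it is equal to $A$ over $Y$, and the fibres over the four cusps have non-separating nodes. Isogenies of semi-abelian schemes in characteristic zero induce isomorphisms of the Lie algebras. Therefore $\sE=\sO_B\oplus\sL$ and $\lambda=1$.
\end{constr}

\begin{lemma}\label{xi.2}
Let $\psi:E\to\bar E$ be an isogeny of degree two, and let $C$ be the stable curve obtained by identifying the origins of $E$ and $\bar E$. Then there exist a point $b\in Y$ and an isomorphism $f_E^{-1}(b)\cong C$, under which $\iota$ corresponds to
$$
(\id,\psi):E\longrightarrow E\times\bar E=J(C).
$$
\end{lemma}
\begin{proof}
Consider the homomorphism
$$
\rho:E\times\bar E\longrightarrow J(C)\mbox{ \ \ with \ \ }
\rho(p,q)=(p-\hat\psi(q),\ \psi(p)+q).
$$
One has $\hat\rho\circ\rho=3$. So $\rho$ is an isogeny of degree nine, and the pullback of the polarization of $J(C)$ is three times the product polarization. The kernel of $\rho$ is maximal isotropic in the group of three-torsion points, and it meets both factors trivially. Hence it is the graph of an isomorphism $\alpha$ inverting the Weil pairing.

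For $b=(\bar E,\alpha)$ we get an isomorphism $A_b\cong J(C)$ of polarized abelian surfaces, which carries $\iota$ to $(\id,\psi)$. In particular $f_E^{-1}(b)$ is the union of two elliptic curves. The decomposition of a principally polarized abelian variety in indecomposable factors is unique, so this isomorphism is induced by an isomorphism of the curves.
\end{proof}

\begin{proposition}\label{xi.3}
Let $F$ be a smooth fibre of $f_E$.
\begin{enumerate}
\item[a.] $X_E$ is non-singular. The morphism $f_E$ has seven singular fibres, each with one node, and $(\delta_0,\delta_1)=(4,3)$.
\item[b.] One has $\iota(E[2])=P(U)$ for a set $U$ of three Weierstrass points of $F$. The monodromy group fixes each point of $U$, and it acts transitively on $W\setminus U$. In particular $f_E$ has sections.
\item[c.] $\pi_1(X_E)\cong\Z^2$, and the vanishing cycles generate the kernel of $\hat\iota_*:H_1(F)\to H_1(E)$.
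\item[d.] $\xi_E^*T_\sM\cong\sO_B\oplus\sO_B(-1)\oplus\sO_B(2)$. For $b\in Y$ the image of the evaluation map
$$
H^0(B,\xi_E^*T_\sM)\longrightarrow S^2(\Lie\,A_b)
$$
is spanned by the squares of the two lines $\Lie\,\iota(E)$ and $\Lie\,\Ker(\hat\iota)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $E$ has no complex multiplication, its three quotients by subgroups of order two are pairwise non-isomorphic. So Lemma~\ref{xi.2} provides three different fibres with a separating node, and the cusps provide four fibres with a non-separating node. By \eqref{eqst.1} one has $\delta_0+2\delta_1=10$. Hence those seven nodes have multiplicity one and there are no others, as claimed in a).

The isogeny $E\times E'_b\to A_b$ has odd degree. So $A_b[2]$ is the orthogonal sum of the non-degenerate planes $E[2]$ and $E'_b[2]$. The monodromy is trivial on the first one. On the second one it acts through the surjection $\Gamma(3)\to{\rm SL}_2(\Z/2)$. Now b) follows from~\ref{st.4}.

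By b) and by Lemma~\ref{st.3} a) the surface $X_E$ is birationally ruled. Since $\chi(\sO_{X_E})=0$, the base of the ruling is an elliptic curve, and $\pi_1(X_E)\cong\Z^2$. By Lemma~\ref{st.5} the span $V$ of the vanishing cycles satisfies $H_1(F)/V\cong\Z^2$. So $V$ is a primitive sublattice of rank two. The classes in $\iota_*H_1(E)$ are invariant under the monodromy, hence by the Picard--Lefschetz formula they are orthogonal to $V$. Their orthogonal complement is $\Ker(\hat\iota_*)$, again of rank two, and one obtains c).

For d) we use the injection
$$
S^2(\sE^\vee)=\sO_B\oplus\sL^{-1}\oplus\sL^{-2}\longrightarrow\xi_E^*T_\sM
$$
from Lemma~\ref{st.2}, an isomorphism over $Y$. The fibres of the first and of the last summand are the squares of $\Lie\,\iota(E)$ and of $\Lie\,E'_b$. Since $E$ is constant, whereas $E'_b$ varies, the differential $d\xi_E:T_B\to\xi_E^*T_\sM$ is non-zero, and over $Y$ its image lies in $\sL^{-2}$. So we get an injection
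$$
\sO_B\oplus\sL^{-1}\oplus T_B\longrightarrow\xi_E^*T_\sM.
$$
The left hand side has degree one. By \eqref{eqst.1} the right hand side has degree $14-13=1$, as well. Hence this map is an isomorphism, and all global sections come from the globally generated summands $\sO_B$ and $T_B$.
\end{proof}

\section{Gluing and smoothing}\label{gl}

\begin{setup}\label{gl.1}
Let $\psi:E_1\to E_2$ be an isogeny of degree two between elliptic curves without complex multiplication. Let $C$ be the union of $E_1$ and $E_2$, glued in the origins, and write $J=J(C)=E_1\times E_2$. Consider the embeddings
$$
\iota_1=(\id,\psi):E_1\longrightarrow J\mbox{ \ \ and \ \ }
\iota_2=(\hat\psi,\id):E_2\longrightarrow J.
$$
For $i=1,2$ let $f_i:X_i\to B_i$ and $\xi_i:B_i\to\sM$ be given by Construction~\ref{xi.1} for $E=E_i$. We apply Lemma~\ref{xi.2} to $\psi$ and to $\hat\psi$, and find points $b_i\in B_i$ and isomorphisms $f_i^{-1}(b_i)\cong C$ under which $\iota$ corresponds to $\iota_i$.

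Let $B_0$ be the nodal curve obtained from $B_1$ and $B_2$ by identifying $b_1$ and $b_2$. Gluing $X_1$ and $X_2$ along $C$ gives a stable family over $B_0$, hence a morphism $\xi_0:B_0\to\sM$.
\end{setup}

\begin{lemma}\label{gl.2}\
\begin{enumerate}
\item The homomorphism $(\hat\iota_1,\hat\iota_2):J\to E_1\times E_2$ is an isomorphism.
\item The planes $\iota_1(E_1[2])$ and $\iota_2(E_2[2])$ in $J[2]$ are orthogonal.
\item The four lines $\Lie\,\iota_i(E_i)$ and $\Lie\,\Ker(\hat\iota_i)$, for $i=1,2$, are pairwise different.
\end{enumerate}
\end{lemma}
\begin{proof}
One has $\hat\iota_1(p,q)=p+\hat\psi(q)$ and $\hat\iota_2(p,q)=\psi(p)+q$. If both are zero, then $q=-\psi(p)$ and $p-2p=0$. This shows (1). Part (2) holds since $\hat\iota_2\circ\iota_1=2\psi$ vanishes on $E_1[2]$. For (3) choose coordinates on the Lie algebras with $d\psi=1$, hence with $d\hat\psi=2$. The four lines are spanned by $(1,1)$, $(2,1)$, $(2,-1)$ and $(1,-1)$.
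\end{proof}

\begin{proposition}\label{gl.3}
One has $H^1(B_0,\xi_0^*T_\sM)=0$ and $h^0(B_0,\xi_0^*T_\sM)=5$.
\end{proposition}
\begin{proof}
The normalization of $B_0$ gives an exact sequence
$$
0\longrightarrow\xi_0^*T_\sM\longrightarrow\xi_1^*T_\sM\oplus\xi_2^*T_\sM
\longrightarrow S^2(\Lie\,J)\longrightarrow 0.
$$
By Proposition~\ref{xi.3} d) the sheaf in the middle has no first cohomology and an eight dimensional space of sections. The image of the latter in $S^2(\Lie\,J)$ contains the squares of the four lines in Lemma~\ref{gl.2} (3). The squares of any three different lines in a plane span its second symmetric power. So the sequence is exact on global sections, and both assertions follow.
\end{proof}

\begin{constr}\label{gl.4}
Let $\sB\subset\BP^2\times\A^1$ be the family of conics $xy=t z^2$, and let $\sB_t$ denote its fibre over $t\in\A^1$. The surface $\sB$ is non-singular. We identify $\sB_0$ with $B_0$, in such a way that $B_1$ is given by $y=0$ and $B_2$ by $x=0$.

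By \cite[Theorem 1.1]{Ols} the morphisms from the fibres of $\sB$ to $\sM$ form a Deligne--Mumford stack
$$
\mathcal H={\rm Hom}_{\A^1}(\sB,\sM\times\A^1),
$$
locally of finite type over $\A^1$. Since $\sM$ is a smooth Deligne--Mumford stack, the obstructions to extending an infinitesimal deformation of $\xi_0$ lie in $H^1(B_0,\xi_0^*T_\sM)$. So Proposition~\ref{gl.3} implies that $\mathcal H\to\A^1$ is smooth of relative dimension five in a neighborhood of $\xi_0$. We choose a section through $\xi_0$ over an \'etale neighborhood of $0$, and we replace $\A^1$ by a small disc. The section defines a family of stable curves
$$
g:\sX\longrightarrow\sB,
$$
whose restriction to $B_i$ is $f_i$. For $t\neq 0$ we write $S_t=g^{-1}(\sB_t)$. This is a projective surface, fibred over $\sB_t\cong\BP^1$.
\end{constr}

\begin{lemma}\label{gl.5}
For small $t\neq 0$ the surface $S_t$ is non-singular, each singular fibre of $S_t\to\sB_t$ has one node, and
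$$
\lambda=2,\ \ \ \ \delta_0=8\mbox{ \ \ and \ \ }\delta_1=6.
$$
\end{lemma}
\begin{proof}
The degree $\lambda$ is constant in the family, hence equal to $1+1$. The fibres of $g$ over $B_0$ have at most one node, so the same holds over a neighborhood of $B_0$. It remains to study how $\sB_t$ meets the pullback of $\Delta$.

By Proposition~\ref{xi.3} a) this divisor meets the smooth part of $B_0$ transversely in twelve points, eight of them over $\Delta_0$ and four over $\Delta_1$. Near each of those it meets $\sB_t$ transversely in one point.

Near the node of $B_0$ we put $z=1$ and use $x$ and $y$ as coordinates on $\sB$. Close to the node of $C$ the family $g$ is given by $uv=\tau(x,y)$, where $\tau$ is an equation for the pullback of $\Delta_1$. Since $X_1$ and $X_2$ are non-singular, $\tau$ has a simple zero on both coordinate axes. So its zero divisor is a non-singular curve $y=ax+\cdots$, with $a\neq 0$. On this curve $t=xy$ vanishes with order two. Hence for small $t\neq 0$ the curve meets $\sB_t$ transversely in two points.
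\end{proof}

\section{The proof of Theorem~\ref{in.1}}\label{pr}

We keep the notations from Section~\ref{gl}. We will verify Theorem~\ref{in.1} for $S=S_t$, with $t\neq 0$ small, and for the involution $\sigma$ introduced in~\ref{st.1}. First we have to compare the topology of $S$ with the one of $X_1$ and $X_2$.

\begin{notations}\label{pr.1}
Choose a small bidisc $N=\{|x|\leq r,\ |y|\leq r\}$ in $\sB$, such that the only singular fibres over $N$ are those over $\tau=0$. All fibres over $N$ are of compact type. So their Jacobians form a family of abelian surfaces over a contractible base, and for each smooth fibre $F$ over $N$ one has identifications
\begin{equation}\label{eqpr.1}
H_1(F)=H_1(J)\mbox{ \ \ and \ \ }J(F)[2]=J[2],
\end{equation}
compatible with parallel transport in $N\setminus\{\tau=0\}$. By~\ref{st.4} the monodromy on the Weierstrass points is trivial over this set. So we identify the Weierstrass points of all those fibres with a single set $W$. Moreover each such $F$ contains a distinguished simple closed curve $c$, the core of the annulus $uv=\tau$.

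The sphere $\sB_t$ is the union of the annulus $\sB_t\cap N$ and of the two discs
$$
D_{1,t}=\{|x|\geq r\}\mbox{ \ \ and \ \ }D_{2,t}=\{|y|\geq r\}.
$$
Let $F_{1,t}$ and $F_{2,t}$ be the fibres over the points $x=r$ and $y=r$ of $\sB_t$. The discs and those fibres are also defined for $t=0$. The disc $D_{i,0}\subset B_i$ contains the six critical values of $f_i$ different from $b_i$.

Choose a system of paths for $f_i$ and $F_{i,0}$ as in Lemma~\ref{st.5}, consisting of six paths in $D_{i,0}$ and of a path to $b_i$ in $N$. The vanishing cycle of the last one is $c$. The pullback of $\Delta$ meets $D_{i,0}$ transversely. Hence for small $t$ the first six paths deform to paths in $D_{i,t}$ ending in critical values. Under the parallel transport $F_{i,0}\cong F_{i,t}$ their vanishing cycles and their monodromies remain the same.
\end{notations}

\begin{claim}\label{pr.2}
$S$ is simply connected.
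\end{claim}
\begin{proof}
By Lemma~\ref{st.5} the maps $\pi_1(F_{i,t})\to\pi_1(S)$ are surjective, and they kill the six vanishing cycles coming from $D_{i,t}$. They also kill $c$. In fact, by the proof of Lemma~\ref{gl.5} the function $\tau$ has a zero on the annulus $\sB_t\cap N$, and $c$ is the vanishing cycle for a path in this annulus ending in such a zero.

So all seven vanishing cycles of $f_i$ are trivial in $\pi_1(S)$. Since $f_i$ has a section, Lemma~\ref{st.5} shows that $\pi_1(S)$ is a quotient of $\pi_1(X_i)\cong\Z^2$. In particular $\pi_1(S)=H_1(S)$.

The fibres $F_{1,t}$ and $F_{2,t}$ can be joined by smooth fibres over $\sB_t\cap N$. Hence via \eqref{eqpr.1} both induce the same surjection $H_1(J)\to H_1(S)$. By Proposition~\ref{xi.3} c) its kernel contains $\Ker(\hat\iota_{1*})$ and $\Ker(\hat\iota_{2*})$. By Lemma~\ref{gl.2} (1) the group $H_1(J)$ is the direct sum of those two subgroups, and $H_1(S)=0$.
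\end{proof}

\begin{claim}\label{pr.3}
The Weierstrass divisor $R\subset S$ contains no section.
\end{claim}
\begin{proof}
Let $U_i\subset W$ be the subset with $\iota_i(E_i[2])=P(U_i)$. By Lemma~\ref{gl.2} (2) one has $P(U_2)=P(U_1)^\perp$, hence $U_2=W\setminus U_1$.

The monodromy group of $f_i$ is generated by the loops around the six critical values in $D_{i,0}$. So its image in the symmetric group of $W$ is contained in the image of the monodromy group of $S\to\sB_t$. By Proposition~\ref{xi.3} b) it acts transitively on $W\setminus U_i$. The two sets $W\setminus U_1$ and $W\setminus U_2$ cover $W$. Hence the monodromy group of $S\to\sB_t$ has no fixed point in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{in.1}]
Part ii) is Claim~\ref{pr.2}. By Lemma~\ref{gl.5} and by \eqref{eqst.2} one has $\chi(\sO_S)=1$ and $e(S)=10$. So Noether's formula gives $K_S^2=2$. Since $S$ is simply connected, one finds $p_g(S)=0$ and $H^2(S,\Z)\cong\Z^8$, and the cohomology in odd degrees vanishes. One has $\lambda+\delta_1=8$, so Claim~\ref{pr.3} and Lemma~\ref{st.3} b) imply that $\omega_S$ is ample.

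Each of the six reducible fibres is the union of two elliptic curves of self-intersection $-1$. Choose one component $G_j$ in each of them, and let $F$ be a smooth fibre. As noted in~\ref{st.1}, $\sigma$ preserves the curves $G_j$. So it fixes the eight classes
$$
K_S,\ F,\ G_1,\ \ldots,\ G_6\in H^2(S,\Z).
$$
Those are linearly independent. In fact, assume that $\alpha K_S+\beta F+\sum\gamma_jG_j\equiv 0$. Intersecting with $F$ gives $\alpha=0$. Then intersecting with $G_j$ gives $\gamma_j=0$, and hence $\beta=0$. Therefore $\sigma$ acts trivially on $H^2(S,\Q)$, and on the torsion free group $H^2(S,\Z)$. Being holomorphic, it acts trivially on $H^0$ and $H^4$, and one obtains iii).
\end{proof}

\section{Pseudo-isotopies and products}\label{is}

Let $V$ be a compact differentiable manifold, possibly with boundary. A {\em pseudo-isotopy} of $V$ is a diffeomorphism of $V\times[0,1]$ which is the identity on $V\times\{0\}$ and near $\partial V\times[0,1]$. Its restriction to $V\times\{1\}$ is said to be {\em pseudo-isotopic to the identity}. We will use the following results.

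\begin{theorem}\label{is.1}
Let $M$ be a closed simply connected differentiable four-manifold, and let $\sigma$ be a diffeomorphism of $M$ acting trivially on $H_*(M)$.
\begin{enumerate}
\item[a.] {\rm (Kreck \cite[Theorem 1]{Kre}; see also \cite{Qui} and \cite{CH})} $\sigma$ is pseudo-isotopic to the identity.
\item[b.] {\rm (Perron \cite{Per}, Quinn \cite[Theorem 1.1]{Qui}; see also \cite{GGHKP})} $\sigma$ is isotopic to the identity through homeomorphisms.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cerf \cite{Cer}; see also \cite{HW}]\label{is.2}
Let $V$ be compact, simply connected and of dimension at least six. Then each diffeomorphism of $V$ which is pseudo-isotopic to the identity is smoothly isotopic to the identity, by an isotopy which is constant near $\partial V$.
\end{theorem}

If $T$ is simply connected, part v) of Theorem~\ref{in.2} follows directly from those two theorems. For curves $T$, hence for threefolds, one has to localize the pseudo-isotopy. The next lemma is a weak form of the known product formula for pseudo-isotopies (see \cite{Hat}). We give a direct proof.

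\begin{lemma}\label{is.3}
Let $M$ and $T$ be closed differentiable manifolds, with $M$ simply connected, $\dim(T)>0$ and $\dim(M)+\dim(T)\geq 6$. If a diffeomorphism $\sigma$ of $M$ is pseudo-isotopic to the identity, then $\sigma\times\id_T$ is smoothly isotopic to the identity.
\end{lemma}
\begin{proof}
By the uniqueness of collars we may assume that the pseudo-isotopy is a product near both ends of the interval. Rescaling the interval gives for each $\eta>0$ a diffeomorphism $P_\eta$ of $M\times[-\eta,\eta]$, equal to the identity near $-\eta$ and equal to $\sigma\times\id$ near $\eta$.

Let $Z$ be either $T$ or $T\times[0,1]$. Consider a differentiable function $h$ on $Z$ and a vector field $\zeta$, tangent to $\partial Z$, with $\zeta(h)=1$ near $h^{-1}(0)$. For small $\eta$ the flow of $\zeta$ identifies $h^{-1}([-\eta,\eta])$ with $[-\eta,\eta]\times h^{-1}(0)$. So one can define a diffeomorphism of $M\times Z$ by
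$$
\Phi(h,\zeta)=\left\{
\begin{array}{ll}
\id&\mbox{ \ over \ }h\leq-\eta,\\
P_\eta\times\id_{h^{-1}(0)}&\mbox{ \ over \ }|h|\leq\eta,\\
\sigma\times\id&\mbox{ \ over \ }h\geq\eta.
\end{array}\right.
$$
For given $h$ the possible vector fields form a convex set, and $\eta$ can be decreased continuously. Hence for $Z=T$ the isotopy class $\Phi(h)$ of this diffeomorphism only depends on $h$. It is defined whenever $0$ is a regular value of $h$.

Choose a partition of unity $\rho_1,\ldots,\rho_k$ on $T$, such that the support of $\rho_i$ lies in the interior of a closed ball $D_i\subset T$. Let $\beta:[0,1]\to[0,1]$ be differentiable, equal to $0$ near $0$ and to $1$ near $1$. For $0<a<1$ put
$$
h_i=\rho_1+\cdots+\rho_i-a\mbox{ \ \ and \ \ }
H_i(p,s)=h_{i-1}(p)+\beta(s)\cdot\rho_i(p).
$$
By Sard's theorem we can choose $a$ such that $0$ is a regular value of all the functions $h_i$ on $T$ and $H_i$ on $T\times[0,1]$. Since $h_0=-a$ and $h_k=1-a$, the classes $\Phi(h_0)$ and $\Phi(h_k)$ are those of the identity and of $\sigma\times\id_T$. It remains to show that $\Phi(h_{i-1})=\Phi(h_i)$.

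Fix a vector field $\zeta$ for $h_{i-1}$ and a compact neighborhood $K$ of the support of $\rho_i$ in the interior of $D_i$. One has $H_i=h_{i-1}$ near $s=0$ and outside of the support of $\rho_i$, and $H_i=h_i$ near $s=1$. So a partition of unity gives a vector field $\widetilde\zeta$ for $H_i$, tangent to the boundary, which is equal to $(\zeta,0)$ near $s=0$ and outside of $K\times[0,1]$. For small $\eta$ the diffeomorphism
$$
\big(\Phi(h_{i-1},\zeta)\times\id_{[0,1]}\big)^{-1}\circ\Phi(H_i,\widetilde\zeta)
$$
of $M\times T\times[0,1]$ is the identity for $s=0$, and its support lies over a compact subset of the interior of $D_i$. Hence it is a pseudo-isotopy of the simply connected manifold $M\times D_i$. By Theorem~\ref{is.2} its restriction to $s=1$ is isotopic to the identity, and the isotopy extends trivially to $M\times T$. This restriction represents $\Phi(h_{i-1})^{-1}\circ\Phi(h_i)$.
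\end{proof}

\begin{proof}[Proof of Theorem~\ref{in.2}]
By parts ii) and iii) of Theorem~\ref{in.1} we can apply Theorem~\ref{is.1} to $S$ and $\sigma$. Its part b) gives iv). Since $T$ has real dimension at least two, part a) and Lemma~\ref{is.3} give v).
\end{proof}

\section{Kuranishi spaces and the proof of Corollary~\ref{in.3}}\label{ku}

Let $S=S_t$ be the surface from Section~\ref{pr}. Since $H^0(S,T_S)=0$, its Kuranishi family is universal, and $\sigma$ acts on the family and on its base $\Def(S)$.

\begin{lemma}\label{ku.1}
One has $\dim(\Def(S))\geq 6$, whereas the fixed locus $Z$ of $\sigma$ in $\Def(S)$ has dimension at most two.
\end{lemma}
\begin{proof}
The first assertion follows from
$$
h^1(S,T_S)-h^2(S,T_S)=10\chi(\sO_S)-2K_S^2=6.
$$
Consider $Z$ with its reduced structure, and let $\sS\to Z$ be the restriction of the Kuranishi family. The involution $\sigma$ extends to an involution of $\sS$ over $Z$. Let $F\subset S$ be a smooth fibre. All fixed points of $\sigma$ on $F$ lie on the fixed curve $R$. Hence $\sS/\sigma\to Z$ is smooth near the curve $F/\sigma\cong\BP^1$, and this curve has trivial normal bundle in $S/\sigma$. Since $H^1(\BP^1,\sO_{\BP^1})=0$, its deformations are parametrized by a space which is smooth of relative dimension one over $Z$.

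Taking preimages, we find that $\sO_S(F)$ extends to an invertible sheaf on $\sS$. The fibres of $\sS\to Z$ are regular surfaces, so on each of them this sheaf has at least two independent sections. By semicontinuity it has exactly two. As $Z$ is reduced, the sections defining $S\to\BP^1$ extend. They give a morphism $\sS\to\BP^1\times Z$, which is again a family of stable curves.

Let $H$ be the base of the universal deformation of the morphism $\BP^1\to\sM$ defining $S$. By Construction~\ref{gl.4} it is non-singular of dimension five. We have just seen that the inclusion $Z\subset\Def(S)$ factors through the classifying map $H\to\Def(S)$. This map is constant along the three dimensional local orbits of ${\rm Aut}(\BP^1)$. So it factors through a germ of dimension two, and $\dim(Z)\leq 2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{in.3}]
Let $T$ be a non-singular hypersurface of degree $n+1$ in $\BP^{n-1}$, and choose $X=S\times T$. Then $\omega_X$ is ample, and $X$ is simply connected if $n\geq 4$. Part a) follows from Theorem~\ref{in.2} v).

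The product of the Kuranishi family of $S$ with $T$ defines a map $\Def(S)\to\Def(X)$. It is injective on tangent spaces, hence an embedding of germs. By Lemma~\ref{ku.1} there are points $p\in\Def(S)$, arbitrarily close to the origin, with $\sigma(p)\neq p$. The action of $\sigma$ on the Kuranishi family gives an isomorphism between the fibres over $p$ and over $\sigma(p)$. In a differentiable trivialization of the family this isomorphism is a diffeomorphism of $S$ close to $\sigma$, hence smoothly isotopic to $\sigma$. By Theorem~\ref{in.2} v) its product with $\id_T$ lies in ${\rm Diff}^0(X)$. So $p$ and $\sigma(p)$ are different points of $\Def(X)$ with the same image in $\Teich(X)$.
\end{proof}

\end{document}
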